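\documentclass[reqno,letterpaper,oneside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}
\newcommand\dto{\overset{\mathrm d}{\to}}
\newcommand\pto{\overset{\mathrm p}{\to}}
\newcommand\con{\leftrightarrow}
\newcommand\ncon{\not\leftrightarrow}
\newcommand\eps{\varepsilon}
\newcommand\bchi{\bar\chi}
\newcommand\dx{\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

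\begin{document}
\title{The critical window for percolation with free boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bond percolation on the $n$-vertex box $\{-N,\dots,N\}^d$ with free boundary conditions, for $d\ge11$. We prove that it has an Erd\H{o}s--R\'enyi critical window of width $\Theta(n^{-1/3})$, lying at the much larger distance $\Theta(N^{-2})$ above the critical probability of $\ZZ^d$. Throughout this window,
(i)~the rescaled component sizes converge to Aldous's limit for $G_{n,p}$, and
(ii)~the rescaled susceptibility and its logarithmic derivative converge to the functions found by Janson and Warnke for $G_{n,p}$.
This confirms a prediction of finite-size scaling theory and a suggestion of Blanc-Renaudie and Nachmias.
\end{abstract}

\section{Introduction}
Where is the critical point of percolation on a finite graph, and what happens there? For the complete graph the answers are known in detail. Write $C_1,C_2,\dots$ for the components in order of decreasing size. Aldous~\cite{Ald} proved that in $G_{n,p}$ with $p=1/n+\lambda n^{-4/3}$ the vector $(|C_i|/n^{2/3})_{i\ge1}$ converges in distribution in $\ell^2$. The limit $\xi(\lambda)$ lists, in decreasing order, the lengths of the excursions above past minima of $B(t)+\lambda t-t^2/2$, where $B$ is a standard Brownian motion.

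For other graphs the first difficulty is to find the critical window. The usual tool is the susceptibility
\[
\chi(p):=\frac1n\,\E_p\sum_i|C_i|^2 ,
\]
where $n$ is the number of vertices. For transitive graphs, Borgs, Chayes, van der Hofstad, Slade and Spencer~\cite{BCHSS1} defined the critical probability by requiring $\chi(p)$ to be a constant multiple of $n^{1/3}$. Nachmias and Peres~\cite{NP} proposed to maximize $\frac{\dx}{\dx p}\log\chi(p)$ instead. Janson and Warnke~\cite{JW} verified this proposal for $G_{n,p}$. They also showed that in the window $\chi(p)/n^{1/3}$ converges, together with its derivatives, to
\begin{equation}\label{def:f}
f(\lambda):=\E\|\xi(\lambda)\|_2^2 .
\end{equation}

The objects $\xi$ and $f$ should be universal among high-dimensional graphs, and for the main transitive examples this is now well understood. Convergence to $\xi$ was proved for the hypercube by Blanc-Renaudie, Broutin and Nachmias~\cite{BBN}, and for high-dimensional tori by Blanc-Renaudie and Nachmias~\cite{BN}. On the torus the critical probability $p_c$ of $\ZZ^d$ lies inside the window~\cite{HH,HMS}, so the infinite lattice tells us where to look.

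The most basic finite piece of $\ZZ^d$, the box $\{-N,\dots,N\}^d$ with free boundary conditions, behaves differently. At $p_c$ its susceptibility is only $\Theta(N^2)=o(n^{1/3})$, see~\cite{CH,HMS}, and its components have at most about $N^4=o(n^{2/3})$ vertices~\cite{Aiz}. Finite-size scaling theory predicts that random graph behaviour reappears at a shifted `pseudocritical' point; see Kenna and Berche~\cite{KB} and Liu, Park and Slade~\cite{LPS}. The analogous statement for hierarchical spin models was proved by Michta, Park and Slade~\cite{MPS}. Blanc-Renaudie and Nachmias~\cite[Section~1.1]{BN} suggested that their limit theorem for the torus should hold for the box at some probability above $p_c$. To our knowledge, even the order of magnitude of the location and width of such a window has not been established. The box is not transitive, and the window must be found in a range where the infinite lattice is already supercritical.

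\subsection{Main results}
Throughout, $d\ge11$ is fixed, $\Lambda=\{-N,\dots,N\}^d$ and $n=|\Lambda|$. We consider bond percolation on the subgraph of the nearest-neighbour lattice $\ZZ^d$ induced by $\Lambda$, and $p_c$ denotes the critical probability of $\ZZ^d$. Our first theorem locates the window and identifies the limit.

\begin{theorem}[Critical window of the box]\label{thm:main}
There are numbers $p_N$, $a_N$, $b_N$ with
\[
p_N-p_c=\Theta(N^{-2}),\qquad a_N=\Theta(1),\qquad b_N=\Theta(1),
\]
such that for every $\lambda\in\RR$ and $p=p_N+(\lambda+o(1))\,a_Nn^{-1/3}$ we have, as $N\to\infty$,
\begin{equation}\label{main:conv}
\Bigl(\frac{|C_i|}{b_Nn^{2/3}}\Bigr)_{i\ge1}\dto\xi(\lambda)\qquad\text{in }\ell^2 .
\end{equation}
\end{theorem}

Since $n^{-1/3}=\Theta(N^{-d/3})=o(N^{-2})$, the point $p_c$ lies far below the window. By monotonicity, $|C_1|/n^{2/3}$ tends in probability to $0$ if $(p-p_N)n^{1/3}\to-\infty$, and to $\infty$ if $(p-p_N)n^{1/3}\to\infty$. Our second theorem shows that the limit functions of~\cite{JW} govern the box as well.

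\begin{theorem}[Susceptibility in the window]\label{thm:main2}
With $p_N,a_N,b_N$ as in Theorem~\ref{thm:main} and $p=p_N+\lambda a_Nn^{-1/3}$,
\begin{equation}\label{main:chi}
\frac{\chi(p)}{b_N^2n^{1/3}}\to f(\lambda)
\qquad\text{and}\qquad
\frac{a_N}{n^{1/3}}\,\frac{\dx}{\dx p}\log\chi(p)\to\frac{\dx}{\dx\lambda}\log f(\lambda),
\end{equation}
uniformly for $\lambda$ in compact sets.
\end{theorem}

By~\cite[Theorem~1.2 and Appendix~A]{JW}, the function $f$ is smooth, $(\log f)'$ is positive and $O(1/|\lambda|)$, $f(\lambda)\to\infty$ as $\lambda\to\infty$, and
\begin{equation}\label{f:asy}
f(\lambda)=|\lambda|^{-1}+O(|\lambda|^{-4})\qquad\text{as }\lambda\to-\infty .
\end{equation}
Hence the equation $\chi(p)=n^{1/3}$ finds the shifted window. Moreover, the set $\mathcal M$ of maximizers of $(\log f)'$ is non-empty and compact, and the logarithmic derivative peaks where it does for $G_{n,p}$.

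\begin{corollary}\label{cor:max}
Fix $K>\max\mathcal M$. The maximum of $\frac{\dx}{\dx p}\log\chi(p)$ over $0<p\le p_N+Ka_Nn^{-1/3}$ is $\Theta(n^{1/3})$, and it is attained only at points $p_N+\lambda a_Nn^{-1/3}$ with $\operatorname{dist}(\lambda,\mathcal M)=o(1)$.
\end{corollary}

The proofs have four parts. In Section~\ref{sec:loc} we locate the window up to $O(n^{-1/3})$. The main point is a bound on the two-point function that remains valid above $p_c$. In Section~\ref{sec:edges} we show that, slightly below the window, the number of edges joining two large components $X,Y$ is typically of order $|X||Y|/n$. In Section~\ref{sec:mult} we improve this to $(\kappa+o(1))|X||Y|/n$, with the same $\kappa$ for all pairs. For this we observe that the connection probabilities between the components of an earlier stage are almost invariant under a positive symmetric kernel, and we deduce from Green's identity that they almost factorize. In Section~\ref{sec:conv} we compare with Aldous's multiplicative random graph, and use a variance bound to show that the centre of the window is not random.

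\subsection{Remarks on related work and open problems}
The strategy of counting edges between slightly subcritical components and then coupling with a multiplicative random graph comes from~\cite{BBN,BN}. On the torus, \cite{BN} proves asymptotic multiplicativity by a multi-round spectral argument, and identifies the constants through an incipient infinite cluster. Our proof of multiplicativity is different and needs only estimates up to constant factors. The two-point bound in Lemma~\ref{lem:plateau} is a free boundary analogue of the torus plateau of Hutchcroft, Michta and Slade~\cite{HMS}. Other borrowed ideas are credited where they are used.

The only facts about $\ZZ^d$ that we need are $d>6$ and the three estimates in Theorem~\ref{thm:known}. The proofs therefore also apply to sufficiently spread-out models with $d>6$, for which these estimates are known~\cite{HS,HHS,CH}.

Two natural questions remain. First, we do not show that $a_N$, $b_N$ and $N^2(p_N-p_c)$ converge. Second, Corollary~\ref{cor:max} does not exclude larger values of the logarithmic derivative far above the window; this would require control of the barely supercritical phase of the box.

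\subsection{Some notation}
Limits are as $N\to\infty$, and $N$ is assumed large whenever needed. The constants $c,C>0$ depend only on $d$ and on any indicated subscripts, and $\asymp$ denotes equality up to such constants. We often use $N^2=o(n^{1/3})$. We identify components with their vertex sets, and sums over $X,Y,\dots$ run over components.

Let $\tau_p(x,y)=\Pr_p(x\con y)$, and let $\tau_p^{(r)}(x,y)$ be the probability of an open path of length at most $r$ from $x$ to $y$, always within $\Lambda$. Put $\bchi(p)=\max_x\E_p|C(x)|$, $\langle z\rangle=\max\{\|z\|_\infty,1\}$ and $g(x,y)=\langle x-y\rangle^{2-d}$. We regard $\tau_p$, $\tau_p^{(r)}$ and $g$ as matrices indexed by $\Lambda$. Products and powers are matrix products, and inequalities are entrywise. Standard convolution estimates give
\begin{equation}\label{conv}
\sum_yg(x,y)\le CN^2,\qquad g^j(x,y)\le C\langle x-y\rangle^{2j-d}\ \ (j=2,3),\qquad g^4(x,x)\le CN,\qquad g^d\le CN^d .
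\end{equation}
The second bound also holds for convolutions over $\ZZ^d$, and the last is Young's inequality with exponent $d/(d-1)$.

We use Russo's formula and the BK inequality freely; see~\cite{Gri}. We also use that, given that certain sets are components, the configuration on their complement is ordinary percolation. The tree-graph inequalities~\cite{AN} give, for $k\ge2$,
\begin{equation}\label{tree}
\E\bigl[|C(x)|;\,x\con y\bigr]\le\bchi\,\tau^2(x,y),\qquad \E\sum_X|X|^k\le C_k\,n\bchi^{\,2k-3}.
\end{equation}
Conditioning on $X$ shows $\E\sum_{X\ne Y}|X|^k|Y|^k\le(\E\sum_X|X|^k)^2$, and so
\begin{equation}\label{var}
\Var\sum_X|X|^k\le\E\sum_X|X|^{2k}\le C_k\,n\bchi^{\,4k-3}.
\end{equation}

\section{Location of the window}\label{sec:loc}
We rely on the following known results.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item[(i)] On $\ZZ^d$ we have $\Pr_{p_c}(x\con y)\le C\langle x-y\rangle^{2-d}$; see~\cite{Hara,FH}.
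\item[(ii)] On $\ZZ^d$ we have $\E_p|C(0)|\le C/(p_c-p)$ for $p<p_c$; see~\cite{AN,FH}.
\item[(iii)] For every $\beta\in(0,1)$ there is $c_\beta>0$ such that $\tau_{p_c}(x,y)\ge c_\beta\,g(x,y)$ whenever $\|x\|_\infty,\|y\|_\infty\le(1-\beta)N$; see~\cite[Theorem~1.2]{CH}.
\end{enumerate}
\end{theorem}

In particular $\chi(p_c)\asymp\bchi(p_c)\asymp N^2$. The aim of this section is the following result.

\begin{theorem}[Bounds up to constants]\label{thm:rough}
There is $\hat p=p_c+\Theta(N^{-2})$ with the following properties.
\begin{enumerate}
\item[(i)] For $p\in[p_c,\hat p]$ we have $\tau_p\le C(g+\chi(p)/n)$ and $\chi(p)\asymp\bchi(p)\asymp(\hat p-p+n^{-1/3})^{-1}$.
\item[(ii)] For $p\le\hat p$, $m\ge CN^4$ and $x\in\Lambda$ we have $\E_p[|C(x)|\wedge m]\le C\sqrt m$.
\item[(iii)] For every $s\ge0$ we have $\bchi(\hat p+sn^{-1/3})\le C_sn^{1/3}$.
\end{enumerate}
\end{theorem}

We prove (i) here. Parts (ii) and (iii) follow from (i) by standard arguments, which are given in Appendix~\ref{app}.

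\subsection{The two-point function above $p_c$}
For $q\le p$ and integers $r\ge1$,
\begin{equation}\label{short}
\tau_p^{(r)}\le(p/q)^r\tau_q
\qquad\text{and}\qquad
\tau_p\le\tau_p^{(r)}+r^{-1}\tau_p^{(r)}\tau_p .
\end{equation}
For the first inequality, retain each $p$-open edge with probability $q/p$. For the second, suppose that a shortest open path from $x$ to $y$ is longer than $r$. Then for each of the $r$ vertices $z$ that follow $x$ on it, there is an open path of length at most $r$ from $x$ to $z$ and an edge-disjoint open path from $z$ to $y$. Now apply BK. Cutting paths according to their length in this way is familiar from~\cite{vdHN}.

\begin{lemma}\label{lem:plateau}
Let $H\ge1$ and $p\in[p_c,p_c+HN^{-2}]$. Then $\bchi(p)\le C_H\chi(p)$ and
\[
\tau_p\le Cg+C_H\,\chi(p)/n,
\]
where $C$ does not depend on $H$.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor N^2/H\rfloor$. By~\eqref{short} and Theorem~\ref{thm:known}(i), $\tau_p^{(\ell)}\le Cg$. Iterate the second inequality in~\eqref{short} $d$ times. Using~\eqref{conv}, and in particular $g^2\le CN^2g$, we obtain
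\[
\tau_p(x,y)\le Cg(x,y)+C_HN^{-2}\langle x-y\rangle^{4-d}+C_H\,\E_p|C(y)|/n .
\]
Summing over $y$ gives $\bchi\le C_H(N^2+\chi)$, and $N^2\le C\chi(p_c)\le C\chi$. This proves the first claim. The middle term is at most $g(x,y)$ when $\langle x-y\rangle\le c_HN$, and at most $C_HN^2/n$ otherwise. This proves the second.
\end{proof}

\subsection{A differential inequality}
Let $\varrho(p)$ be the largest eigenvalue of $\tau_p$. It is simple, hence differentiable in $p$, and $\chi\le\varrho\le\bchi$. We adapt the argument of Aizenman and Newman~\cite{AN} to $\varrho$; working with the operator norm of $\tau_p$ follows Hutchcroft~\cite{Hut1}. It is essential that the constant $c_1$ below does not depend on $H$.

\begin{lemma}\label{lem:diff}
There is $c_1>0$ such that for every $H\ge1$ there is $c_H>0$ with the following property. If $p\in[p_c,p_c+HN^{-2}]$ and $\chi(p)\le c_Hn^{1/3}$, then $c_1\varrho^2\le\varrho'\le C\varrho^2$.
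\end{lemma}

\begin{proof}
Let $\phi$ be the positive unit eigenvector, so that $\varrho'=\langle\phi,\tau'\phi\rangle$. Russo's formula and BK give $\tau'\le C\tau J\tau$, where $J$ is the adjacency matrix. The upper bound follows.

For the lower bound let $r\ge2$ be an integer and $P=\tau_p^{(r)}/r$. Put $q=(1-1/r)p_c$. By~\eqref{short}, for large $N$ we have $P(u,v)\le P^*(v-u)$, where $P^*(z)$ is $C/r$ times the $\ZZ^d$ two-point function at $q$. Then $\max P^*\le C/r$, and $\sum_zP^*(z)\le C$ by Theorem~\ref{thm:known}(ii). Hence $\sum_zP^*(z)\langle z\rangle^{6-d}\to0$ as $r\to\infty$. Insert Lemma~\ref{lem:plateau} for each factor $\tau$ in $\tau P\tau^2$. A term containing the constant matrix $C_H\chi/n$ is bounded using the row sums of the other factors. Thus
\[
(\tau P\tau^2)(x,x)\le C\sum_zP^*(z)\langle z\rangle^{6-d}+C_H\chi^3/n\le\tfrac14 ,
\]
where we first fix $r$, independently of $H$, and then choose $c_H$. Also, \eqref{short} gives $\varrho\le(r+\varrho)\langle\phi,P\phi\rangle$, so $\langle\phi,P\phi\rangle\ge1/2$ for large $N$.

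Write $\phi(S)=\sum_{x\in S}\phi(x)$ and $Q(u,v)=\E[\phi(C(u))\phi(C(v));\,u\ncon v]$. By BK, deleting a set $S$ reduces $\tau(v,y)$ by at most $\sum_{z\in S}\tau(v,z)\tau(z,y)$. Apply this with $S=C(u)$, and use the tree-graph bound $\E[\phi(C(u));u\con z]\le\varrho\sum_x\tau(u,x)\tau(x,z)\phi(x)$. We get
\[
\varrho^{-2}Q(u,v)\ge\phi(u)\phi(v)-\sum_{x,z}\phi(x)\phi(z)\,\tau(u,x)\tau(x,z)\tau(z,v).
\]
Multiply by $P(u,v)$ and sum over $u,v$. The subtracted term becomes the quadratic form at $\phi$ of the symmetric matrix with entries $\tau(x,z)\,(\tau P\tau)(x,z)$, whose row sums are at most $1/4$. Therefore $\sum_{u,v}P(u,v)Q(u,v)\ge\varrho^2/4$.

Finally, if $P(u,v)>0$, fix a path in $\Lambda$ of length at most $r$ from $u$ to $v$. Suppose $x\con u\ncon v\con y$, and open the edges of this path one at a time. Just before $x$ and $y$ become connected, an edge of the path is pivotal for $x\con y$. This changes at most $r$ edges, and each edge lies on at most $C_r$ of the fixed paths. By Russo's formula, $\sum_{u,v}P(u,v)Q(u,v)\le C_r\langle\phi,\tau'\phi\rangle=C_r\varrho'$.
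\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}(i)]
Choose $c_0$ with $\varrho(p_c)\ge c_0N^2$, and fix $H=1+1/(c_0c_1)$. As long as Lemma~\ref{lem:diff} applies, $1/\varrho$ decreases at rate at least $c_1$. Since $1/\varrho$ stays positive and $\chi(p_c)=o(n^{1/3})$, there is $\hat p\in[p_c,p_c+HN^{-2}]$ with $\chi(\hat p)=c_Hn^{1/3}$. Integrating gives $1/\varrho(p)-1/\varrho(\hat p)\asymp\hat p-p$ for $p\in[p_c,\hat p]$. Together with Lemma~\ref{lem:plateau} this proves (i). Taking $p=p_c$ shows $\hat p-p_c\asymp N^{-2}$.
\end{proof}

We record some consequences. Part (i) and~\eqref{conv} give, for $p\in[p_c,\hat p]$,
\begin{equation}\label{traces}
\tau^2\le C(g^2+\chi^2/n),\qquad \Tr(g\tau^2)\le Cn,\qquad \Tr(g\tau^3)\le CN^2n .
\end{equation}
Part (ii) gives, for $p\le\hat p$ and $m\ge CN^4$,
\begin{equation}\label{small}
\E\sum_{|X|\le m}|X|^2\le Cn\sqrt m .
\end{equation}
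From now on we use the parametrization
\[
p(s):=1-(1-\hat p)\,e^{-sn^{-1/3}} .
\]
For $s<s'$ we obtain $p(s')$-percolation from $p(s)$-percolation by \emph{sprinkling}: each edge receives an independent Poisson number of marks with mean $(s'-s)n^{-1/3}$, and marked edges are opened. For $1\le K\le\log N$ and $p=p(-K)$ we have
\begin{equation}\label{moments}
\chi\asymp\bchi\asymp n^{1/3}/K\qquad\text{and}\qquad \E\sum_X|X|^3\asymp n\chi^3 .
\end{equation}
For the lower bound on the third moment, apply~\eqref{small} with $m=c\chi^2$ and $c$ small. It shows that components larger than $m$ contribute at least half of $\E\sum_X|X|^2$.

\section{Edges between components}\label{sec:edges}
In this section $K\ge1$ is fixed and $p=p(-K)$. For distinct components $X,Y$ let $\Delta(X,Y)$ be the number of lattice edges between them, and put $\Delta(X,X)=0$. Define a kernel and a measure on the set of components by
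\[
w(X,Y):=\frac{n\,\Delta(X,Y)}{|X||Y|},\qquad \mu(X):=\frac{|X|^2}{n\chi}.
\]
The total mass of $\mu$ has expectation $1$. Integrals are with respect to $\mu$ in each variable, and $\mu^2$ is the product measure. We show that $w$ is typically of order one, uniformly in $K$.

\begin{theorem}\label{thm:edges}
\begin{enumerate}
\item[(i)] For all $K,L\ge1$ we have $\limsup_N\E\iint w\,(w\wedge L)\le C$.
\item[(ii)] For every $\eps>0$ there is $\gamma\in(0,1]$ such that, for all $K\ge1$,
\[
\limsup_N\E\,\mu^2\{(X,Y):X\ne Y,\ w(X,Y)<\gamma\}\le\eps .
\]
\end{enumerate}
\end{theorem}

In both proofs $\delta>0$ is fixed and $m=\delta\chi^2$. A component is \emph{large} if it has at least $m$ vertices, and \emph{small} otherwise.

\subsection{Upper bound}
\begin{proof}[Proof of Theorem~\ref{thm:edges}(i)]
Sum over oriented edges $uv$ and condition on $C(u)$. By Theorem~\ref{thm:rough}(ii),
\[
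\E\iint_{X\text{ small}}w=\frac1{n\chi^2}\sum_{uv}\E\bigl[|C(u)||C(v)|;\ |C(u)|<m,\ u\ncon v\bigr]\le C\sqrt\delta .
\]
With $\delta=L^{-2}$, pairs containing a small component thus contribute at most $C$. The other pairs contribute at most $\chi^{-2}\,\E\sum_{X,Y\text{ large}}\Delta(X,Y)^2$.

The last sum counts pairs of oriented edges $uv$, $u'v'$ such that $u\con u'$, $v\con v'$, and $C(u)$, $C(v)$ are distinct and large. Define $r$ by $r^{2-d}=\chi/n$, and note that $r=o(N)$. If $\langle u-u'\rangle>r$, the probability of this event is at most $\tau(u,u')\tau(v,v')\le C(\chi/n)^2$. Such pairs contribute at most $C\chi^2$ in total.

If $\langle u-u'\rangle\le r$, bound the indicator that both components are large by $|C(u)||C(v)|/m^2$. By~\eqref{tree} and~\eqref{traces}, such pairs contribute at most
\[
\frac{Cn\chi^2}{m^2}\sum_{\langle z\rangle\le r}\bigl(\langle z\rangle^{4-d}+\chi^2/n\bigr)^2
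\le\frac{C}{\delta^2}\Bigl(\frac{nN}{\chi^2}+\frac{r^d}{n}\chi^2\Bigr)=o(\chi^2).\qedhere
\]
\end{proof}

\subsection{Lower bound}
We first show, by a last-exit decomposition as in potential theory, that two typical components are joined by many short open paths through the rest of the box. We then convert these paths into edges.

\begin{proof}[Proof of Theorem~\ref{thm:edges}(ii)]
Fix $\beta\in(0,1)$ and $U\ge1$, and let $\Lambda'=\{x:\|x\|_\infty\le(1-\beta)N\}$. The \emph{core} of a component $X$ is
\[
X^\circ:=\Bigl\{x\in X\cap\Lambda':\ \sum_{x'\in X}g(x,x')\le U\Bigr\}.
\]
By~\eqref{tree} and~\eqref{traces},
\[
\E\sum_X|X|\,|X\setminus X^\circ|\le|\Lambda\setminus\Lambda'|\,\bchi+U^{-1}\bchi\Tr(g\tau^2)\le C(\beta+U^{-1})\,n\chi .
\]
Call $X$ \emph{good} if it is large and $|X^\circ|\ge|X|/2$. By the last display and~\eqref{small}, the expected $\mu$-measure of the other components is at most $C(\beta+U^{-1}+\sqrt\delta)$. Conditioning on such a component shows that the same bound holds for the expected $\mu^2$-measure of the distinct pairs that are not both good. Fix $\beta,U,\delta$ so that this is at most $\eps/2$. For the rest of the proof, constants may depend on $\beta,U,\delta$, but not on $K$ or $\gamma$. Let $\cB$ be the set of pairs of distinct good components with $w(X,Y)<\gamma$. It suffices to prove $\E\mu^2(\cB)\le C\gamma+o(1)$.

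By~\eqref{short}, \eqref{conv} and Theorem~\ref{thm:known}, we can choose an integer $\ell=\Theta(N^2)$ such that
\begin{equation}\label{bulk}
\tau_{p_c}^{(\ell)}(x,y)\ge\tau_{p_c}(x,y)-CN^2\ell^{-1}g(x,y)\ge cN^2/n\qquad(x,y\in\Lambda').
\end{equation}
A \emph{bridge} from $X$ to $Y$ is a quadruple $(x',u,v,y')$ such that $x'\in X$, $y'\in Y$, $u,v\notin X\cup Y$, the pairs $x'u$ and $vy'$ are lattice edges, and $u$ is joined to $v$ by an open path of length at most $\ell$. Let $\cN(X,Y)$ be the number of bridges.

\smallskip\noindent\emph{Step 1: there are many bridges.}
Condition on the components $X$ and $Y$, where $(X,Y)\in\cB$. In an independent $p_c$-percolation, consider an open path of length at most $\ell$ from $x\in X^\circ$ to $y\in Y^\circ$. Let $y'$ be its first vertex in $Y$, and let $x'$ be its last vertex in $X$ before $y'$. The part between $x'$ and $y'$ is either a single edge or has its interior outside $X\cup Y$. By BK and $p\ge p_c$,
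\[
\sum_{x\in X^\circ,\,y\in Y^\circ}\tau^{(\ell)}_{p_c}(x,y)\le C\Bigl(\max_{x'}\sum_{x\in X^\circ}g(x,x')\Bigr)\Bigl(\max_{y'}\sum_{y\in Y^\circ}g(y',y)\Bigr)\Bigl(\Delta(X,Y)+\E[\cN(X,Y)\mid X,Y]\Bigr).
\]
If $x^*$ is a point of $X^\circ$ nearest to $x'$, then $g(x,x')\le2^{d-2}g(x,x^*)$ for all $x\in X^\circ$. So both maxima are at most $2^{d-2}U$. The left side is at least $cN^2|X||Y|/n$ by~\eqref{bulk}, whereas $\Delta(X,Y)\le|X||Y|/n$. Hence $\E[\cN(X,Y)\mid X,Y]\ge cN^2|X||Y|/n$, and
\begin{equation}\label{many}
\E\sum_{(X,Y)\in\cB}|X||Y|\,\cN(X,Y)\ge cN^2n\chi^2\,\E\mu^2(\cB).
\end{equation}
Call a bridge \emph{light} if its component $Z=C(u)$ satisfies $\Delta(Z,Y)\le\gamma m^2/n$, and \emph{heavy} otherwise.

\smallskip\noindent\emph{Step 2: heavy bridges are negligible.}
We bound $\E\sum_{X\ne Y}|X||Y|\sum_{\text{bridges}}\Delta(Z,Y)$. Given $Y$ and $Z$, the sum over $x'$ and $X$ contributes a factor at most $C\chi$. Given $Y$, suppose that $u$ is joined to $v$ by an open path of length at most $\ell$, and that $v\con v'$. Then some vertex $z$ has edge-disjoint open paths to $u$, $v$ and $v'$, the first two of length at most $\ell$. We have $\tau_p^{(\ell)}\le Cg$ by~\eqref{short}, so the sum over $u$ contributes $CN^2$. The vertices $v,v'$ are neighbours of vertices $y',y''\in Y$, and replacing them by $y',y''$ costs a constant factor. By~\eqref{tree} and~\eqref{traces}, our expectation is therefore at most
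\[
C\chi N^2\,\E\sum_Y|Y|\sum_{y',y''\in Y}(g\tau)(y',y'')\le C\chi^2N^2\Tr(g\tau^3)\le CN^4n\chi^2 .
\]
Dividing by $\gamma m^2/n$, we see that heavy bridges contribute $O(N^2n^{-1/3})\cdot N^2n\chi^2=o(N^2n\chi^2)$ to the left side of~\eqref{many}, for fixed $K$ and $\gamma$.

\smallskip\noindent\emph{Step 3: light bridges give edges.}
The contribution of light bridges is the expected number of tuples $(x,y,x',u,v,y')$ such that $(X,Y)=(C(x),C(y))\in\cB$ and $(x',u,v,y')$ is a light bridge from $X$ to $Y$. Given such a tuple, open the edge $x'u$. This multiplies the probability of the configuration by $p/(1-p)$. In the new configuration $C(x)=X\cup Z$, the edge $vy'$ joins $C(x)$ to $Y$, and
\[
\Delta(X\cup Z,Y)\le\gamma|X||Y|/n+\gamma m^2/n\le2\gamma\,|X\cup Z||Y|/n .
\]
The edge $ux'$ is now pivotal for $v\con x$. It is therefore one of the first $\ell+1$ edges of any fixed shortest open path from $v$ to $x$. So the new configuration and $(x,y,v,y')$ have at most $\ell+1$ preimages, and light bridges contribute at most
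\[
C\ell\;\E\sum_{X\ne Y:\,w(X,Y)\le2\gamma}|X||Y|\,\Delta(X,Y)\le\frac{C\gamma\ell}{n}\,\E\sum_{X\ne Y}|X|^2|Y|^2\le C\gamma N^2n\chi^2 .
\]
Comparing with~\eqref{many} gives $\E\mu^2(\cB)\le C\gamma+o(1)$.
\end{proof}

\section{Asymptotic multiplicativity}\label{sec:mult}
For a configuration with components $A,B,\dots$ define
\[
\cD:=\min_{\kappa\ge0}\ \sum_{A\ne B}|A||B|\,\Bigl|\Delta(A,B)-\kappa\frac{|A||B|}{n}\Bigr| .
\]
At $p(-K)$ with $K$ fixed, the natural order of $\sum_{A\ne B}|A||B|\Delta(A,B)$ is $n\chi^2=\Theta(n^{5/3})$. The following theorem is the main step of the paper.

\begin{theorem}\label{thm:mult}
For every fixed $K\ge1$ we have $\cD/n^{5/3}\pto0$ at $p=p(-K)$.
\end{theorem}

\subsection{A lemma on positive kernels}
Let $\mu$ be a measure on a finite set. For kernels $k,t$ write
\[
(kt)(x,y)=\int k(x,z)t(z,y)\,\dx\mu(z),\qquad \|t\|=\iint|t|,\qquad \bar t(x)=\int t(x,y)\,\dx\mu(y).
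\]
We measure the distance of $t$ from rank one by
\[
\cR(t):=\iiiint\bigl|t(x,y)t(x',y')-t(x,y')t(x',y)\bigr| .
\]
The next lemma is a stable form of the classical argument that positive harmonic functions of an irreducible recurrent kernel are proportional.

\begin{lemma}\label{lem:kernel}
Let $t,k_0,k$ be non-negative symmetric kernels with $k_0\le L_0$, $k\le L$ and $\|t\|\le M$, where $M\ge1$. Let $\gamma>0$, and put
\[
\eps_0=\|t-k_0t\|,\qquad \eps_1=\|t-kt\|,\qquad \zeta=\mu^2\{k<\gamma\}.
\]
If $\eps_1\le1$ then, with an absolute constant $C$,
\[
\cR(t)\le CM^2\bigl(\eps_0+\eps_1+L_0^2\zeta+\sqrt{L\eps_1/\gamma}\bigr).
\]
\end{lemma}

\begin{proof}
Let $s=kt$. Then $\|s\|\le2M$ and $\cR(t)\le\cR(s)+6M\eps_1$. We split the integral defining $\cR(s)$ according to whether $k(x,x')<\gamma$.

The part with $k(x,x')<\gamma$ is at most $2\iint_{k<\gamma}\bar s(x)\bar s(x')$. We have $k_0\bar t\le L_0M$ and $\int|\bar s-k_0\bar t|\le\eps_0+\eps_1$, so $\int(\bar s-L_0M)_+\le\eps_0+\eps_1$. This part is therefore at most $2L_0^2M^2\zeta+8M(\eps_0+\eps_1)$.

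For the other part fix $y,y'$. Let $\varphi=s(\cdot,y)$ and $\psi=s(\cdot,y')$, with integrals $\Phi$ and $\Psi$, which we may assume positive. Put $h=\varphi/\Phi+\psi/\Psi$, and choose $\sigma$ with values in $[0,1]$ such that $\psi/\Psi=\sigma h$. Then
\[
D(x,x'):=\varphi(x)\psi(x')-\varphi(x')\psi(x)=\Phi\Psi\,h(x)h(x')\bigl(\sigma(x')-\sigma(x)\bigr).
\]
Since $k$ is symmetric and $D$ is antisymmetric,
\[
\iint k(x,x')\,|D(x,x')|\,|\sigma(x')-\sigma(x)|
=2\int\sigma\cdot\bigl(\psi\,(k\varphi-\varphi)-\varphi\,(k\psi-\psi)\bigr).
\]
Let $e(y)=\int|s(\cdot,y)-t(\cdot,y)|$. As $k\varphi-\varphi=k(s(\cdot,y)-t(\cdot,y))$, we have $|k\varphi-\varphi|\le Le(y)$ pointwise, and likewise for $\psi$. So the last display is at most $2L(\Psi e(y)+\Phi e(y'))$. By Cauchy--Schwarz and $\int h=2$,
\[
\iint_{k\ge\gamma}|D|\le2(\Phi\Psi)^{1/2}\bigl(2L(\Psi e(y)+\Phi e(y'))/\gamma\bigr)^{1/2}.
\]
Integrating over $y,y'$ and using Cauchy--Schwarz once more bounds this part by $2\|s\|(4L\|s\|\eps_1/\gamma)^{1/2}$.
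\end{proof}

\subsection{Connections between blocks}
Fix $K\ge1$ and an auxiliary constant $K_1\ge2K$. Let $\omega_1$ be a configuration at $p(-K_1)$. We obtain a configuration $\omega_2$ at $p(-K)$ by sprinkling with mean $\eta=(K_1-K)n^{-1/3}$. Write $\chi_1,\chi_2$ for the two susceptibilities, and put
\[
R:=\chi_2/\chi_1\asymp K_1/K,\qquad \theta:=\eta\chi_1\asymp1 .
\]
The components $X,Y,Z$ of $\omega_1$ are called \emph{blocks}, and $w$ and $\mu$ refer to them. The letters $A,B$ denote components of $\omega_2$, and $\cC(X)$ is the one containing $X$. We write $\Pr_1$ and $\E_1$ for probability and expectation given $\omega_1$.

Condition only on two given sets $X,Z$ being blocks. Then $\omega_2$ is $p(-K)$-percolation outside $X\cup Z$, and each edge leaving $Z$ is marked with probability at most $\eta$. Let $\cC^X(Z)$ be the component of $Z$ in $\omega_2$ after deleting $X$. Then
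\begin{equation}\label{grow}
\E\bigl[|\cC^X(Z)|\bigm|X,Z\bigr]\le|Z|+2d\eta|Z|\bchi(p(-K))\le CR|Z| .
\end{equation}
Exploring first $\cC^Z(X)$, and then the component of $Z$ in its complement, gives similarly
\begin{equation}\label{grow2}
\E\bigl[|\cC(X)||\cC(Z)|;\ \cC(X)\ne\cC(Z)\bigm|X,Z\bigr]\le CR^2|X||Z| .
\end{equation}

Define
\[
T(X,Y):=\Pr_1\bigl(\cC(X)=\cC(Y)\bigr),\qquad t(X,Y):=\frac{n\chi_1}{R\,|X||Y|}\,T(X,Y).
\]
Then $n\chi_2\|t\|=\E_1\sum_A|A|^2$, so $\E\|t\|=1$. For $L\ge1$ let
\[
k_L:=\theta\,(w\wedge L),\qquad e(L):=\E\iint(w-L)_+ .
\]
We have $L(w-L)_+\le w(w\wedge L)$ and $\sum_{0\le j<J}2^j(w-2^j)_+\le2w(w\wedge2^J)$. So Theorem~\ref{thm:edges}(i) shows that, for fixed $L,J$ and large $N$,
\begin{equation}\label{excess}
e(L)\le C/L\qquad\text{and}\qquad\min_{0\le j<J}2^je(2^j)\le C/J .
\end{equation}

\begin{lemma}\label{lem:inv}
For all $L\ge1$ we have $\E\|t-k_Lt\|\le C\bigl(e(L)+R^{-1}+LK_1^{-1/4}\bigr)$.
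\end{lemma}

\begin{proof}
Let $W(X,Z)=\eta\min\{\Delta(X,Z),L|X||Z|/n\}$. With ordinary matrix products,
\begin{equation}\label{inv:norm}
\|t-k_Lt\|=\frac1{n\chi_2}\sum_{X,Y}|X||Y|\,\bigl|T-WT\bigr|(X,Y).
\end{equation}
We bound the positive and negative parts separately.

For $X\ne Y$, a union bound over the first marked edge of a path from $X$ to $Y$ gives $T(X,Y)\le\sum_Z\eta\Delta(X,Z)\Pr_1(Y\subseteq\cC^X(Z))$. Hence, for all $X,Y$,
\[
(T-WT)(X,Y)\le\mathbf 1_{\{X=Y\}}+\sum_Z(\eta\Delta-W)(X,Z)\,\Pr_1\bigl(Y\subseteq\cC^X(Z)\bigr).
\]
The first term contributes $1/R$ to the expectation of~\eqref{inv:norm}. The factor $(\eta\Delta-W)(X,Z)$ depends only on the sets $X,Z$. By~\eqref{grow}, the second term therefore contributes at most $C\theta e(L)$.

In the other direction, consider the multigraph on the blocks whose edges are the marks. By the Mecke formula for Poisson variables,
\[
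\sum_Z\eta\Delta(X,Z)\,\Pr_1\bigl(\cC(Z)=\cC(Y)\ne\cC(X)\bigr)
\]
is the expected number of marks at $X$ that are pivotal for connecting $X$ to $Y$. There is at most one such mark, since all of them lie on any self-avoiding path from $X$ to $Y$. So the sum is at most $T(X,Y)$, and
\[
(WT-T)(X,Y)\le\sum_ZW(X,Z)\,\Pr_1\bigl(\cC(X)=\cC(Z)=\cC(Y)\bigr).
\]
This contributes at most
\[
\frac{\eta L}{n^2\chi_2}\,\E\Bigl[\max_X|X|\cdot\sum_A|A|^3\Bigr]
\]
to the expectation of~\eqref{inv:norm}. By~\eqref{tree}, $\E\max_X|X|^4\le Cn\chi_1^5$. By~\eqref{tree}, \eqref{var} and $\chi_2^3\le Cn$, we have $\E(\sum_A|A|^3)^2\le Cn^2\chi_2^6$. The contribution is thus at most $CLn^{-3/4}\chi_1^{1/4}\chi_2^2\le CLK_1^{-1/4}$.
\end{proof}

\begin{lemma}\label{lem:rank}
For every $\eps>0$, if $K_1$ is large enough then $\limsup_N\Pr(\cR(t)>\eps)\le\eps$.
\end{lemma}

\begin{proof}
Let $L_0\ge1$, $\gamma\in(0,1]$ and an integer $J\ge1$ be parameters. Let $L=2^j$, where $j$ attains the minimum in~\eqref{excess}; it is deterministic but may depend on $N$. Apply Lemma~\ref{lem:kernel} with $k_0=k_{L_0}$, $k=k_L$ and threshold $\theta\gamma$. Since $\theta\asymp1$, on the event $\{\|t\|\le M,\ \eps_1\le1\}$ we have
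\[
\cR(t)\le CM^2\bigl(\eps_0+\eps_1+L_0^2\zeta+\sqrt{L\eps_1/\gamma}\bigr),\qquad\text{where }\zeta=\mu^2\{w<\gamma\}.
\]
By Lemma~\ref{lem:inv} and~\eqref{excess}, for large $N$,
\[
\E\eps_0\le C\bigl(L_0^{-1}+R^{-1}+L_0K_1^{-1/4}\bigr),\qquad
\E\eps_1\le\E[L\eps_1]\le C\bigl(J^{-1}+2^JR^{-1}+4^JK_1^{-1/4}\bigr).
\]
By~\eqref{tree}, the diagonal contributes at most $CK_1^{-3}$ to $\E\zeta$. By Theorem~\ref{thm:edges}(ii), the remainder of $\E\zeta$ can be made arbitrarily small by a choice of $\gamma$ that does not depend on $K_1$. Finally $\Pr(\|t\|>M)\le1/M$. The claim follows from Markov's inequality if we choose $M$, $L_0$, $\gamma$, $J$ and $K_1$ in this order.
\end{proof}

\subsection{From blocks to components}
Lemma~\ref{lem:rank} says, in effect, that all large components of $\omega_2$ contain the same mixture of blocks.

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Fix $L\ge1$. For an $\omega_1$-measurable function $h$ on the blocks with $0\le h\le L$, put
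\[
\langle h\rangle_t:=\frac{\int h\,\bar t}{\|t\|},\qquad h[A]:=\sum_{X\subseteq A}|X|\bigl(h(X)-\langle h\rangle_t\bigr).
\]
Integrating over $x'$ and $y'$ inside the absolute value in $\cR(t)$ shows that $t$ is within $\cR(t)/\|t\|$ of $\bar t\otimes\bar t/\|t\|$ in the norm $\|\cdot\|$. Hence
\[
\E_1\sum_Ah[A]^2=n\chi_2\iint\bigl(h(X)-\langle h\rangle_t\bigr)\bigl(h(Y)-\langle h\rangle_t\bigr)\,t(X,Y)\le n\chi_2L^2\,\frac{\cR(t)}{\|t\|},
\]
and Cauchy--Schwarz gives
\begin{equation}\label{lln}
\E_1\sum_A|A|\,\bigl|h[A]\bigr|\le n\chi_2L\sqrt{\cR(t)} .
\end{equation}

Let $v_X(Y)=w(X,Y)\wedge L$, $u(X)=\langle v_X\rangle_t$ and $\kappa=\langle u\rangle_t$. For $A\ne B$ put
\[
\Delta_L(A,B):=\frac1n\sum_{X\subseteq A,\,Y\subseteq B}|X||Y|\,v_X(Y)\le\Delta(A,B).
\]
By~\eqref{grow2} and~\eqref{excess},
\begin{equation}\label{trunc}
\E\sum_{A\ne B}|A||B|\,(\Delta-\Delta_L)(A,B)\le CR^2n\chi_1^2\,e(L)\le Cn\chi_2^2/L .
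\end{equation}
Furthermore,
\[
n\Delta_L(A,B)-\kappa|A||B|=\sum_{X\subseteq A}|X|\,v_X[B]+|B|\,u[A].
\]
We multiply the absolute value of each term on the right by $|A||B|$ and sum over $A\ne B$. Given $\omega_1$ and one component of $\omega_2$, the remaining components are stochastically smaller than they are given $\omega_1$ alone. For the first term we condition on $B$. By~\eqref{lln}, its $\E_1$-expectation is at most
\[
\sum_X|X|\,\E_1|\cC(X)|\cdot\E_1\sum_B|B|\,\bigl|v_X[B]\bigr|\le(n\chi_2)^2L\,\|t\|\sqrt{\cR(t)} .
\]
For the second term we condition on $A$ and obtain the same bound. Therefore
\begin{equation}\label{final}
\E_1\sum_{A\ne B}|A||B|\,\Bigl|\Delta_L(A,B)-\kappa\frac{|A||B|}n\Bigr|\le2n\chi_2^2\,L\,\|t\|\sqrt{\cR(t)} .
\end{equation}
The law of $\cD=\cD(\omega_2)$ does not depend on $L$ or $K_1$. Choose $L$ large in~\eqref{trunc}, and then $K_1$ large in~\eqref{final}, using Lemma~\ref{lem:rank} and $\E\|t\|=1$. Markov's inequality gives $\cD/(n\chi_2^2)\pto0$.
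\end{proof}

\section{Convergence in the window}\label{sec:conv}
We now prove the main results. For a finite vector $y$ of positive weights and $q\ge0$, join each pair $i\ne j$ independently with probability $1-e^{-qy_iy_j}$. Let $\mathbf W(y,q)$ be the decreasing vector of the total weights of the components.

\begin{theorem}[{Aldous~\cite[Proposition~4]{Ald}}]\label{thm:aldous}
Consider a sequence of pairs $(y,q)$ and write $\sigma_k(y)=\sum_iy_i^k$. If
\[
\frac{\sigma_3(y)}{\sigma_2(y)^3}\to1,\qquad \frac{\max_iy_i}{\sigma_2(y)}\to0,\qquad q-\frac1{\sigma_2(y)}\to\lambda\in\RR,
\]
then $\mathbf W(y,q)\dto\xi(\lambda)$ in $\ell^2$.
\end{theorem}

\subsection{Component sizes}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:mult} we can choose $K=K_N\to\infty$, with $K\le\log N$, so slowly that
\begin{equation}\label{slow}
K^{21}\cD/n^{5/3}\pto0\qquad\text{at }p(-K).
\end{equation}
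Let $\omega$ be a configuration at $p(-K)$, and let $\kappa=\kappa(\omega)$ attain the minimum in $\cD$. Call a component $A$ of $\omega$ \emph{big} if $|A|\ge K^{-10}n^{2/3}$. Put
\[
m_k:=\E\sum_A\bigl(|A|/n^{2/3}\bigr)^k,\qquad \alpha:=m_3^{1/3}/m_2 .
\]
By~\eqref{moments}, $m_2\asymp K^{-1}$, $m_3\asymp K^{-3}$ and $\alpha\asymp1$. Let $y$ be the vector of the weights $\alpha|A|/n^{2/3}$ of the big components. By~\eqref{var} and~\eqref{small}, $\sigma_k(y)/(\alpha^km_k)\pto1$ for $k=2,3$. By~\eqref{tree}, $\E\max_iy_i^4\le CK^{-5}$. So the first two conditions of Theorem~\ref{thm:aldous} hold in probability.

Let $\mathbf Y(s)$ be the vector $(\alpha|C_i|/n^{2/3})_{i\ge1}$ at $p(s)$, and put
\[
q(s):=(K+s)\frac{\kappa}{\alpha^2},\qquad \Gamma:=q(0)-\frac1{\sigma_2(y)} .
\]

\smallskip\noindent\emph{Step 1: coupling.}
We claim that for any bounded sequence $s=s_N$ there is a coupling with
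\begin{equation}\label{couple}
\|\mathbf Y(s)-\mathbf W(y,q(s))\|_2\pto0 .
\end{equation}
Sprinkle $\omega$ with mean $\eta=(K+s)n^{-1/3}$. Big components $A,B$ are joined directly with probability $1-e^{-\eta\Delta(A,B)}$. In the graph defining $\mathbf W(y,q(s))$ they are joined with probability $1-e^{-\eta\kappa|A||B|/n}$. These probabilities differ in total by at most $\eta K^{20}\cD/n^{4/3}$, which tends to $0$ in probability by~\eqref{slow}. So we may assume that the two graphs on the big components coincide.

It remains to restore the other components. Suppose two vertices are connected at $p(s)$, but not through big components only. Then a self-avoiding path of components between them contains a component $Z$ of $\omega$ that is not big. Condition on $Z$ and apply BK. By~\eqref{small} and Theorem~\ref{thm:rough}(iii), the expected number of such ordered pairs of vertices is at most
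\[
\E\sum_{Z\text{ not big}}\bigl(|Z|+2d\eta|Z|\,\bchi(p(s))\bigr)^2=O(K^2)\cdot n\bigl(K^{-10}n^{2/3}\bigr)^{1/2}=o(n^{4/3}).
\]
Thus $\|\mathbf Y\|_2^2-\|\mathbf W\|_2^2\pto0$. The partial sums of $\mathbf Y$ dominate those of $\mathbf W$, so summation by parts gives $\langle\mathbf W,\mathbf Y-\mathbf W\rangle\ge0$. Hence $\|\mathbf Y-\mathbf W\|_2^2\le\|\mathbf Y\|_2^2-\|\mathbf W\|_2^2$, which proves~\eqref{couple}.

\smallskip\noindent\emph{Step 2: $\Gamma$ is tight.}
By~\eqref{var} and~\eqref{moments}, for fixed $s\le-1$,
\begin{equation}\label{Yvar}
\E\|\mathbf Y(s)\|_2^2\asymp|s|^{-1}\qquad\text{and}\qquad\Var\|\mathbf Y(s)\|_2^2\le C|s|^{-5}.
\end{equation}
Since $\|\mathbf Y(0)\|_2\ge\|\mathbf Y(s)\|_2$, Chebyshev's inequality shows that $1/\|\mathbf Y(0)\|_2$ is tight. By Theorem~\ref{thm:rough}, $\|\mathbf Y(0)\|_2$ is tight too.

On the other hand, $\|\mathbf W(y,q)\|_2$ is stochastically increasing in $q$. By Theorem~\ref{thm:aldous}, on the event $\Gamma\ge\lambda$ the variable $\|\mathbf W(y,q(0))\|_2$ is asymptotically stochastically at least $\|\xi(\lambda)\|_2$, and on the event $\Gamma\le\lambda$ it is at most this. Now $\|\xi(\lambda)\|_2$ tends in probability to $\infty$ as $\lambda\to\infty$, and to $0$ as $\lambda\to-\infty$. By~\eqref{couple}, $\Gamma$ must be tight.

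It follows that $\kappa/\alpha^2=(\Gamma+1/\sigma_2(y))/K$ is asymptotically deterministic:
\[
\kappa/\alpha^2-\nu_N\pto0,\qquad\text{where }\nu_N:=(\alpha^2Km_2)^{-1}\asymp1 .
\]
Consequently, for bounded $s$,
\begin{equation}\label{drift}
q(s)-1/\sigma_2(y)-(\Gamma+\nu_Ns)\pto0 .
\end{equation}

\smallskip\noindent\emph{Step 3: $\Gamma$ is asymptotically deterministic.}
Pass to any subsequence along which $\Gamma\dto\Gamma_\infty$ and $\nu_N\to\nu>0$. Apply Theorem~\ref{thm:aldous} conditionally on $\omega$, using Skorokhod's representation theorem. By~\eqref{couple} and~\eqref{drift}, for each fixed $s$ the vector $\mathbf Y(s)$ converges in distribution to a vector which, given $\Gamma_\infty$, has the law of $\xi(\Gamma_\infty+\nu s)$.

Variance is lower semicontinuous under convergence in distribution, and it does not increase when we take a conditional expectation. So~\eqref{def:f} and~\eqref{Yvar} give
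\[
\Var f(\Gamma_\infty+\nu s)\le C|s|^{-5}\qquad(s\le-1).
\]
Let $\Gamma_\infty'$ be an independent copy of $\Gamma_\infty$. By~\eqref{f:asy},
\[
s^2\bigl(f(\Gamma_\infty+\nu s)-f(\Gamma'_\infty+\nu s)\bigr)\to(\Gamma_\infty-\Gamma'_\infty)/\nu^2\qquad\text{as }s\to-\infty .
\]
The second moment of the left side is $O(1/|s|)$. By Fatou's lemma, $\Gamma_\infty$ is constant. As the subsequence was arbitrary, $\Gamma-\gamma_N\pto0$, where $\gamma_N=O(1)$ is a median of $\Gamma$.

\smallskip
By~\eqref{couple}, \eqref{drift} and Theorem~\ref{thm:aldous}, we now have $\mathbf Y(s_N)\dto\xi(\lambda)$ whenever $\gamma_N+\nu_Ns_N\to\lambda$. For bounded $s$ we have $p(s)=\hat p+(1-\hat p)(s+o(1))n^{-1/3}$. Hence~\eqref{main:conv} holds with
\[
p_N:=p(-\gamma_N/\nu_N),\qquad a_N:=(1-\hat p)/\nu_N,\qquad b_N:=1/\alpha .
\]
Finally, $p_N=\hat p+O(n^{-1/3})=p_c+\Theta(N^{-2})$.
\end{proof}

\subsection{The susceptibility and its derivative}
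\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $f_N(\lambda)=\chi(p_N+\lambda a_Nn^{-1/3})/(b_N^2n^{1/3})$. This is the expected squared norm of the vector in~\eqref{main:conv}. By~\eqref{var} and Theorem~\ref{thm:rough}(iii), that squared norm is bounded in $L^2$ for fixed $\lambda$. So Theorem~\ref{thm:main} gives $f_N(\lambda)\to f(\lambda)$. The convergence is locally uniform, because each $f_N$ is increasing and $f$ is continuous.

By Lemma~\ref{lem:second} and Theorem~\ref{thm:rough}(iii), the functions $f_N''$ are uniformly bounded on compact sets. Hence $f_N'\to f'$ locally uniformly. Since $f>0$, this proves~\eqref{main:chi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:max}]
The bound $\tau'\le C\tau J\tau$ from the proof of Lemma~\ref{lem:diff} is valid whenever $p$ is bounded away from $1$, and it gives $\chi'/\chi\le C\bchi$. By Theorem~\ref{thm:rough}(i) and monotonicity of $\bchi$, for each fixed $K'\ge1$ the logarithmic derivative is at most $Cn^{1/3}/K'$ for all $p\le\hat p-K'n^{-1/3}$. For large $K'$ this is smaller than its value at $p_N$. On the remaining interval the claim follows from the uniform convergence in~\eqref{main:chi}.
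\end{proof}

\appendix
\section{Bounds obtained by varying $p$}\label{app}
Here we prove Theorem~\ref{thm:rough}(ii)--(iii) and the bound on $\chi''$ used above. All parameters $p,q$ in the two lemmas lie in $[p_c,(1+p_c)/2]$. The first lemma uses the relative entropy method of Dewan and Muirhead~\cite{DM}, as applied to component sizes by Hutchcroft~\cite{Hut3}.

\begin{lemma}\label{lem:entropy}
For $m\ge1$ we have $\E_p[|C(x)|\wedge m]\le C\bigl(1+m(p-q)^2\bigr)\bchi(q)$.
\end{lemma}

\begin{proof}
Explore $C(x)$ one edge at a time, stopping when it is exhausted or at least $m$ vertices have been found. This determines $F=|C(x)|\wedge m$ and examines at most $2dF$ edges. Let $\pi_p$ be the law of the record of the exploration. The squared Hellinger distance is at most the relative entropy, so the chain rule gives
\[
\|\sqrt{\pi_p}-\sqrt{\pi_q}\|_2^2\le D_{\mathrm{KL}}(\pi_q\,\|\,\pi_p)\le C(p-q)^2\,\E_qF .
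\]
By the triangle inequality, $\sqrt{\E_pF}\le\sqrt{\E_qF}+\sqrt m\,\|\sqrt{\pi_p}-\sqrt{\pi_q}\|_2$. Finally $\E_qF\le\bchi(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}(ii)--(iii)]
For (ii) we may assume $p=\hat p$, by monotonicity. Apply Lemma~\ref{lem:entropy} with $q=\hat p-m^{-1/2}$. We have $q\ge p_c$ when $m\ge CN^4$, and then $\bchi(q)\le C\sqrt m$ by part~(i).

For (iii) let $p=\hat p+sn^{-1/3}$, and let $m\ge n^{2/3}$ be an integer. Lemma~\ref{lem:entropy} with $q=\hat p$ gives
\[
\Pr_p(|C(x)|\ge m)\le C(1+s^2)n^{-1/3}\qquad\text{for all }x .
\]
Hence $\Pr_p(|C_1|\ge m)\le C(1+s^2)n^{2/3}/m$, and we can fix $m\le C_sn^{2/3}$ so that this is at most $1/2$.

We finish with a splitting argument from~\cite{Hut2}. Suppose $|C(x)|\ge m+2djm$, and take a spanning tree of $C(x)$ rooted at $x$. A minimal rooted subtree with at least $m$ vertices has at most $2dm$ vertices. We can therefore cut off $j$ such subtrees in turn and leave at least $m$ vertices attached to $x$. By BK,
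\[
\Pr_p\bigl(|C(x)|\ge m+2djm\bigr)\le2^{-j}\,\Pr_p(|C(x)|\ge m).
\]
Summing over $j\ge0$ gives $\E_p|C(x)|\le C\,\E_p[|C(x)|\wedge m]\le C_sn^{1/3}$, by Lemma~\ref{lem:entropy} again.
\end{proof}

\begin{lemma}\label{lem:second}
We have $|\chi''(p)|\le C\bchi(p)^3$.
\end{lemma}

\begin{proof}
Explore all edges incident to $C(x)$. A record with $i$ open and $j$ closed edges has probability $p^i(1-p)^j$, and $i+j\le2d|C(x)|$. With $S=i/p-j/(1-p)$ we have
\[
\frac{\dx^2}{\dx p^2}\E_p|C(x)|=\E_p\bigl[|C(x)|\,(S^2+\partial_pS)\bigr],\qquad|\partial_pS|\le C|C(x)| .
\]
The variable $S$ is the final value of a martingale with bounded increments and $i+j$ steps. Burkholder's inequality gives $\E S^4\le C\,\E|C(x)|^2$. By Cauchy--Schwarz, the second derivative is at most $C\,\E|C(x)|^2$ in absolute value. Now average over $x$ and use~\eqref{tree}.
\end{proof}

\end{document}
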